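\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Cd}{\mathcal{C}_\delta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

\title[Gradient regularity for parabolic equations]{Gradient regularity for solutions of a general class of parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local H\"older continuity of the spatial gradient for bounded weak solutions of
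\[
u_t-\Div\cA(x,t,Du)=f
\]
in any dimension $N\ge2$, when $\cA$ is $\delta$-monotone in the gradient variable and H\"older continuous in $(x,t)$, and $f$ has the summability required by the heat equation. This covers the gradient flow of every quasiuniformly convex integrand, although its singular and degenerate sets can coexist and can be dense. We also prove a transfer principle which needs no bound on the ellipticity ratio: for any locally H\"older field $A$ with a power modulus of monotonicity, Lipschitz solutions of $u_t=\Div A(Du)$ have continuous gradient if and only if the stationary ones do.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main results}
Let $N\ge2$ and let $A:\R^N\to\R^N$ be continuous and monotone. We study the continuity of the spatial gradient of solutions of
\begin{equation}\label{P}
u_t=\Div A(Du),
\end{equation}
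and how it is related to the same question for
\begin{equation}\label{E}
\Div A(Du)=0.
\end{equation}
Our main interest is in the \emph{$\delta$-monotone} fields of Kovalev \cite{K}. These are the ones which, for some $\delta\in(0,1]$, satisfy
\[
(A(z)-A(w))\cdot(z-w)\ge\delta\,|A(z)-A(w)|\,|z-w|\qquad\forall\,z,w\in\R^N .
\]
For a non-constant $A=DF$ this means that $F$ is quasiuniformly convex in the sense of \cite{KM}, that is, $F$ is a convex $C^1\cap W^{2,1}_{\rm loc}$ function with $\lambda_{\max}(D^2F)\le H\lambda_{\min}(D^2F)$ a.\,e.\ (see \cite[Lemma 2.5]{MM}). Only the ratio of the eigenvalues is controlled. The singular set, where they blow up, and the degenerate set, where they vanish, can each be dense \cite{KM}, and both can be present for the same integrand \cite[Example 2.4]{MM}.

Marino and Mosconi \cite{MM} proved that minimisers of these integrands are locally Lipschitz. For the $p$-Laplacian, the theory goes on to H\"older continuity of the gradient, to the evolution equation, and to equations with coefficients and sources. Our first theorem takes all these steps for the whole $\delta$-monotone class, variational or not.

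We write $X=(x,t)$, $|X|=|x|+|t|^{1/2}$ and $\Omega_T=\Omega\times(0,T)$, with $\Omega\subseteq\R^N$ open. A \emph{weak solution} of
\begin{equation}\label{full}
u_t-\Div\cA(X,Du)=f\qquad\text{in }\Omega_T
\end{equation}
is a distributional solution with $(1+|\cA(X,Du)|)(1+|Du|)\in L^1_{\rm loc}(\Omega_T)$.

\begin{theorem}\label{main}
Let $\cA:\Omega_T\times\R^N\to\R^N$ be continuous, with $\cA(X,\cdot)$ non-constant and $\delta$-monotone for every $X$. Assume that, for some $C_\cA>0$ and $\beta\in(0,1]$,
\begin{equation}\label{coef}
|\cA(X,z)-\cA(Y,z)|\le C_\cA\,|X-Y|^\beta\,(1+|\cA(Y,z)|)\qquad\forall\,X,Y,z,
\end{equation}
and that, for some $q_1,q_2\in[1,\infty]$,
\begin{equation}\label{source}
f\in L^{q_2}(0,T;L^{q_1}(\Omega)),\qquad \frac N{q_1}+\frac2{q_2}<1.
\end{equation}
Then every locally bounded weak solution of \eqref{full} satisfies $Du\in C^{\alpha,\alpha/2}_{\rm loc}(\Omega_T)$, where $\alpha=\alpha(N,\delta,\beta,q_1,q_2)>0$.
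\end{theorem}

One half of the proof has nothing to do with the ellipticity ratio, and it yields a general principle. Say that $A$ is \emph{of power type} if for each $\Lambda>0$ there are $\Gamma>0$, $\kappa\in(0,1]$ and $m\ge2$ such that
\begin{equation}\label{power}
|A(z)-A(w)|\le\Gamma|z-w|^\kappa,\qquad (A(z)-A(w))\cdot(z-w)\ge\Gamma^{-1}|z-w|^m
\end{equation}
for $|z|,|w|\le\Lambda$. By a \emph{Lipschitz solution} we mean a distributional solution with bounded spatial gradient.

\begin{theorem}\label{transfer}
Let $A$ be of power type. Every Lipschitz solution of \eqref{P} in $\R^N\times(-\infty,0]$ is independent of time, and the following are equivalent.
\begin{enumerate}
\item[(i)] Every Lipschitz solution of \eqref{E} in the unit ball is $C^1$.
\item[(ii)] Every Lipschitz solution of \eqref{E} in $\R^N$ is affine.
\item[(iii)] Every Lipschitz solution of \eqref{P}, in any open cylinder, has a spatial gradient which is continuous in $(x,t)$.
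\end{enumerate}
\end{theorem}

\begin{remark}[Comments on the statements]\
\begin{itemize}
\item Boundedness cannot be dropped in Theorem \ref{main}, since the $p$-Laplace evolution has unbounded weak solutions for $p<2N/(N+2)$, see \cite{Di}. Equality in \eqref{source} is not admissible even for the heat equation. The exponent $\alpha$ comes from a compactness argument and is not explicit.
\item The choice $q_2=\infty$ includes bounded solutions of $-\Div DF(Du)=f$ with $f\in L^q$, $q>N$. This is the range in which a gradient bound is predicted in \cite[Remark 1.2]{MM}.
\item By Theorem \ref{transfer}, each elliptic $C^1$ theorem for fields of power type is also a parabolic one. For instance, in the plane (i) holds for $A=DF$ with $F$ strictly convex and $C^2$ \cite{DS}, and for $A(z)=(|z_1|^{p-2}z_1,|z_2|^{p-2}z_2)$ with any $p>1$ \cite{BB}. Hence (iii) holds for the latter field. It also holds for the gradient of any strictly convex real analytic $F$ on $\R^2$, which is of power type by the \L ojasiewicz inequality.
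\end{itemize}
\end{remark}

\subsection{The r\^ole of the gradient structure}
The classical approach differentiates \eqref{P} and treats functions of $Du$ as subsolutions of a porous medium type equation with diffusivity $|DA(Du)|$. Once singular and degenerate values coexist, the scalar model of this situation has no regularity. Indeed, for $N\ge3$ let
\[
W(y)=(1+y^4)^{-1/8},\qquad Z(y)=\int_y^\infty s\,(1+s^4)^{-17/8}\Big(N+2+\big(N-\tfrac52\big)s^4\Big)\,ds .
\]
Both functions are bounded and strictly decreasing to $0$ on $[0,\infty)$, and $W''+(N-1)W'/y=yZ'/2$. Define $\phi$ by $\phi(Z)=W$ and $\phi(0)=0$. Then $\phi'$ is positive and smooth in $(0,Z(0))$, blows up like $v^{-4/5}$ at $v=0$, and vanishes linearly at $v=Z(0)$. The function
\[
v(x,t)=Z\big(|x|/\sqrt{-t}\big)\quad\text{for }t<0,\qquad v(x,t)=0\quad\text{for }t\ge0,
\]
is a bounded weak solution of $v_t=\Delta\phi(v)$ which is discontinuous at the origin. Stationary solutions, on the other hand, are continuous because $\phi(v)$ is harmonic.

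Thus the scalar analogues of both theorems are false, and one has to use that $Du$ is a gradient. We do not differentiate the equation, but compare $u$ with its own translations and dilations.

\subsection{Outline of the proof}
There are three main steps.

The first shows that the slope of $u$ along short segments is controlled by its slope along longer ones. We test the equation for $u(x+s\xi)-u(x)$ and integrate in the length $s$. The weight in this equation depends on $Du(x)$ but not on $s$, so a one-dimensional Poincar\'e inequality in $s$ is available however irregular the weight is. It follows that a solution close to an affine function has almost constant gradient.

The second is specific to the evolution. We compare an ancient solution with a slight parabolic dilation of it, centred at a time $-T$. The two differ by $O(|x|/T)$ at time $-T$, and by a fixed time shift at time $0$. A weighted energy estimate shows that the difference has no time to grow, so the solution is stationary. These two steps give Theorem \ref{transfer}.

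The third verifies condition (ii) for $\delta$-monotone fields. Let $K$ be the convex hull of the gradient image. In each direction there is a long segment on which the slope of $u$ is almost maximal. The caps of $K$ which are much wider than high cannot all be visited by $Du$ on a large set, whereas such a segment forces a large set. Hence some cap is about as high as it is wide, and then Harnack's inequality makes $K$ small. An iteration over intrinsic cylinders completes the proof of Theorem \ref{main}.

\subsection{Related results}
Gradient H\"older continuity for the $p$-Laplace evolution is due to DiBenedetto and Friedman \cite{DF}; see \cite{BDGLS} for the corresponding Schauder theory. Systems with radial structure and general growth are treated by Ok, Scilla and Stroffolini \cite{OSS}. The closest parabolic result is Antonini's Schauder theory for scalar equations with Orlicz growth \cite{A}. In these works the ellipticity is measured by a function of $|Du|$, so that only the origin can be singular or degenerate. Theorem \ref{main} removes this restriction. It does not cover the merely measurable time dependence allowed in \cite{A}, because our second step needs the limiting equation to be autonomous.

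For \eqref{E} with a $\delta$-monotone field, $C^{1,\alpha}$ regularity in the plane is proved in \cite[Chapter 16]{AIM}. In higher dimension and for $A=DF$, the Sobolev regularity of $DF(Du)$ is obtained in \cite{GM} and the Lipschitz bound in \cite{MM}. Without a bound on the ellipticity ratio, (i) is known for large classes of planar fields \cite{DS,BB,LL}, while Mooney \cite{Mo} showed that strict convexity alone is not enough in $\R^4$.

Several of our tools adapt known ideas. Gradient bounds through two-point functions appear in \cite{IL,AC}, and the use of a scaling symmetry to control time increments goes back to B\'enilan and Crandall \cite{BC}. Rigidity along segments of maximal slope is familiar from infinity harmonic functions \cite{CE}. Section \ref{s5} is modelled on the Macbeath regions of the cap covering theorem \cite{BL}, and the intrinsic cylinders are those of \cite{DF}.

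\subsection{Structure of the paper}
Section \ref{s2} recalls the facts we need on $\delta$-monotone fields. Section \ref{s3} contains the gradient estimates, and Section \ref{s4} the proof of Theorem \ref{transfer}. A lemma of convex geometry is proved in Section \ref{s5} and used in Section \ref{s6} to obtain the Liouville theorem. Section \ref{s7} passes from weak to Lipschitz solutions, and Theorem \ref{main} is proved in Section \ref{s8}.

\medskip
{\bf Notations.} Balls are centred at the origin unless a centre is shown, and $Q_r=B_r\times(-r^2,0]$. Affine functions $\ell$ depend on $x$ only. Bounds on gradients are understood almost everywhere. The letters $C,c$ denote positive constants depending on $N$ and on $\delta$, or on the constants in \eqref{power}, and we write $f\simeq g$ if $cf\le g\le Cf$.

Testing \eqref{P} with a bump function of width $|t-s|^{1/2}$ shows that Lipschitz solutions satisfy
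\begin{equation}\label{time}
|u(x,t)-u(x,s)|\le C|t-s|^{1/2}
\end{equation}
away from the lateral boundary. We always use this continuous representative. Test functions depending on a solution are justified by mollification.

\section{$\delta$-monotone fields}\label{s2}

Let $A$ be continuous, non-constant and $\delta$-monotone. By Kovalev's theorem \cite{K} (see also \cite[Section 2]{MM}), $A$ is a quasiconformal homeomorphism of $\R^N$, and there is $\kappa=\kappa(N,\delta)\in(0,1)$ such that
\begin{equation}\label{qs}
\frac{|A(y)-A(z)|}{|A(w)-A(z)|}\le C\,\eta\Big(\frac{|y-z|}{|w-z|}\Big),\qquad \eta(s)=\max\{s^\kappa,s^{1/\kappa}\}.
\end{equation}
Sums and inverses of such fields are again $\delta$-monotone. Set
\[
a(z,s)=\max_{|w-z|\le s}|A(w)-A(z)|.
\]
From \eqref{qs} and the triangle inequality we get
\begin{equation}\label{a}
\begin{gathered}
a(z,|w-z|)\simeq|A(w)-A(z)|,\qquad a(z,\sigma s)\le C\eta(\sigma)\,a(z,s),\\
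a(w,s)\le2\,a(z,s+|w-z|).
\end{gathered}
\end{equation}

Let $\Cd$ be the class of these fields normalised by $A(0)=0$ and $a(0,1)=1$. For $A\in\Cd$ and $|z|\le\Lambda$, \eqref{a} places $a(z,1)$ between two positive constants depending on $N,\delta,\Lambda$. Therefore \eqref{power} holds with this $\kappa$, with $m=1+1/\kappa$, and with $\Gamma=\Gamma(N,\delta,\Lambda)$. Moreover
\begin{equation}\label{growth}
c|z|^\kappa\le|A(z)|\le C|z|^{m-1}\qquad\text{for }|z|\ge1,
\end{equation}
and $\Cd$ is compact for locally uniform convergence.

Given a point $(x_0,t_0)$, an affine function $\ell$ with slope $p$, and $r,\lambda>0$, we define the \emph{intrinsic rescaling}
\begin{equation}\label{scale}
\tau=\frac{r^2\lambda}{a(p,\lambda)},\quad
\tilde u(x,t)=\frac{(u-\ell)(x_0+rx,t_0+\tau t)}{r\lambda},\quad
\tilde A(z)=\frac{A(p+\lambda z)-A(p)}{a(p,\lambda)} .
\end{equation}
Then $\tilde A\in\Cd$. If $u_t-\Div V=f$, then $\tilde u_t-\Div\tilde V=\tilde f$, where
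\[
\tilde V=\frac{V-A(p)}{a(p,\lambda)},\qquad \tilde f=\frac{r\,f}{a(p,\lambda)}
\]
are evaluated at $(x_0+rx,t_0+\tau t)$. If $V=A(Du)$, then $\tilde V=\tilde A(D\tilde u)$.

\begin{lemma}\label{algebra}
Let $A\in\Cd$. For all $y,z,w\in\R^N$,
\begin{equation}\label{three}
(A(z)-A(w))\cdot(z-y)\ge-C\,|A(w)-A(y)|\,|w-y|.
\end{equation}
Moreover, there are convex, increasing, doubling functions $\varphi,\psi$ such that
\begin{equation}\label{young}
\varphi(|z|)\simeq|A(z)|\,|z|\simeq\psi(|A(z)|),\qquad |y|\,|z|\le C\big(\psi(|y|)+\varphi(|z|)\big).
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{three} is at least $|A(z)-A(w)|\,(\delta|z-w|-|w-y|)$. This is non-negative unless $|z-w|<|w-y|/\delta$, and in that case $|A(z)-A(w)|\le C|A(w)-A(y)|$ by \eqref{qs}.

Let $\varphi(s)=\int_0^sa(0,\sigma)\,d\sigma$, and let $\psi$ be the same function built from $A^{-1}$. The equivalences follow from \eqref{a}. For the last inequality write $y=A(w)$, and note that either $|z|\le|w|$ or $|y|\le C|A(z)|$.
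\end{proof}

\begin{proposition}\label{harnack}
If $A\in\Cd$, every non-negative Lipschitz solution of \eqref{E} in $B_\rho$ satisfies $\sup_{B_{\rho/2}}u\le C\inf_{B_{\rho/2}}u$.
\end{proposition}

\begin{proof}
By \eqref{a}, the function $g(s)=\int_0^sa(0,\sigma)\,d\sigma/\sigma$ is comparable to $a(0,s)$. Hence $g\in C^1(0,\infty)$ and
\[
c\le sg'(s)/g(s)\le C,\qquad A(z)\cdot z\ge c|z|\,g(|z|),\qquad |A(z)|\le Cg(|z|).
\]
Under these conditions the Harnack inequality is proved by Lieberman \cite{L}, with a constant depending only on $N$ and on the constants above.
\end{proof}

\section{Slopes along segments}\label{s3}

Fix $\xi\in\R^N$ with $|\xi|\le1$, and $L\in\R$. For a function $u$ which is Lipschitz in $x$ we set, omitting the time variable,
\begin{equation}\label{Phi}
\begin{gathered}
S_su(x)=\frac{u(x+s\xi)-u(x)}s,\\
\Phi(x,s)=u(x+s\xi)-u(x)-Ls,\qquad \Psi(x)=\max_{0\le s\le1}\Phi_+(x,s).
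\end{gathered}
\end{equation}
If $u$ solves \eqref{P}, then for each fixed $s$
\begin{equation}\label{eqPhi}
\Phi_t=\Div\big(A(Du+D\Phi)-A(Du)\big).
\end{equation}

\begin{lemma}\label{line}
For every $b\ge1$ and a.\,e.\ $x$ such that $S_1u(x)\le L$,
\[
\Psi(x)^b\le b\int_{\{s\in(0,1):\,\Phi(x,s)>0\}}\Phi^{b-1}\,|D\Phi|\,ds .
\]
\end{lemma}

\begin{proof}
The function $\Phi_+(x,\cdot)$ vanishes at $s=0$ and at $s=1$. We have $\partial_s\Phi=\xi\cdot D\Phi+c_x$, where $c_x=\xi\cdot Du(x)-L$ does not depend on $s$. If $c_x\le0$, then $\partial_s\Phi\le|D\Phi|$, and we integrate $\partial_s\Phi_+^b$ from $0$ to a maximum point. If $c_x>0$, then $-\partial_s\Phi\le|D\Phi|$, and we integrate from a maximum point to $1$.
\end{proof}

\begin{lemma}\label{halve}
Assume \eqref{power} on $\overline B_\Lambda$. There is $\gamma=\gamma(N,m)>0$ with the following property. If $R\ge2$, if $u$ solves \eqref{P} with $|Du|\le\Lambda$ in $B_{R+1}\times(-R,0]$, and if $S_1u\le L$ in $B_R\times(-R,0]$, then
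\[
S_{1/2}u(0,0)\le L+CR^{-\gamma}.
\]
\end{lemma}

\begin{proof}
We may assume $|L|\le\Lambda$, so that $\Phi$ is bounded by $C$ and is $C$-Lipschitz in $(x,s)$. Let $0\le\chi\le1$ vanish on the parabolic boundary of $B_R\times(-R,0]$, with $\chi=1$ on $B_1\times\{0\}$ and $|D\chi|+|\chi_t|\le C/R$. Put $n=(m-1)(N+1)$. Testing \eqref{eqPhi} with $\Phi_+^n\chi^{N+2}$ and integrating in $s$ gives
\[
\int_0^1\!\!\int_{B_1}\Phi_+^{n+1}\Big|_{t=0}dx\,ds+\int_0^1\!\!\iint\Phi_+^{n-1}|D\Phi|^m\chi^{N+2}\,dX\,ds\le\frac CR\iint\Psi^n\chi^{N+1}\,dX .
\]
Lemma \ref{line} with $b=(n+m-1)/m$ and H\"older's inequality yield
\[
\Psi^{n+m-1}\le C\int_0^1\Phi_+^{n-1}|D\Phi|^m\,ds.
\]
Setting $\Theta=\Psi^{m-1}\chi$ and using Young's inequality, we obtain
\[
\int_0^1\!\!\int_{B_1}\Phi_+^{n+1}\Big|_{t=0}dx\,ds\le\iint\Big(\frac CR\,\Theta^{N+1}-c\,\Theta^{N+2}\Big)dX\le C\,\frac{R^{N+1}}{R^{N+2}} .
\]
By the Lipschitz bound, the left-hand side is at least $c$ times the $(n+N+2)$-th power of the value of $\Phi_+$ at $x=0$, $t=0$, $s=1/2$.
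\end{proof}

\begin{proposition}\label{epsreg}
Assume \eqref{power} on $\overline B_\Lambda$. For each $\eps>0$ there is $\sigma\in(0,1)$, depending only on $\eps$, $N$ and the constants in \eqref{power}, such that if $u$ solves \eqref{P} with $|Du|\le\Lambda$ and $|u-\ell|\le\sigma$ in $Q_1$ for some affine $\ell$, then $|Du-D\ell|\le\eps$ in $Q_{1/2}$.
\end{proposition}

\begin{proof}
Fix a unit vector $\xi$. Let $r_j=2^{-j}\sqrt\sigma$ and
\[
\rho_0=\tfrac34,\quad\rho_{j+1}=\rho_j-r_j^{1/2},\qquad L_0=\xi\cdot D\ell+2\sqrt\sigma,\quad L_{j+1}=L_j+Cr_j^{\gamma/2}.
\]
For small $\sigma$ we have $\rho_j\ge1/2$ and $L_j\le\xi\cdot D\ell+\eps$ for all $j$.

We claim that $S_{r_j}u\le L_j$ in $Q_{\rho_j}$. This is clear for $j=0$. Given the claim for $j$ and a point $(x_0,t_0)\in Q_{\rho_{j+1}}$, apply Lemma \ref{halve} with $R=r_j^{-1/2}$ to $u(x_0+r_jx,t_0+r_j^2t)/r_j$, which solves the same equation. This proves the claim for $j+1$. Letting $j\to\infty$ gives $\xi\cdot Du\le\xi\cdot D\ell+\eps$ in $Q_{1/2}$, and $\xi$ is arbitrary.
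\end{proof}

\begin{corollary}\label{lip}
There is $\Lambda_0=\Lambda_0(N,\delta)$ such that, for $A\in\Cd$, every Lipschitz solution of \eqref{P} in $Q_{2/3}$ with $|u|\le1$ satisfies $|Du|\le\Lambda_0$ in $Q_{1/2}$. Lipschitz solutions of \eqref{E} in $B_\rho$ satisfy
\begin{equation}\label{lipE}
|Du|\le\frac{\Lambda_0}\rho\,\osc_{B_\rho}u\qquad\text{in }B_{\rho/2}.
\end{equation}
\end{corollary}

\begin{proof}
Take $\sigma$ from Proposition \ref{epsreg}, for the class $\Cd$, $\Lambda=1$ and $\eps=1/2$. Suppose that $|Du|\le\lambda$ in $Q_\rho$, with $\lambda\ge1$ and $\rho\le2/3$. Put $d=1/(\sigma^2\lambda)$ and suppose $\rho-d\ge1/2$.

At any point of $Q_{\rho-d}$ use \eqref{scale} with $\ell=0$ and $r=1/(\sigma\lambda)$. Since $r\le d$ and $\tau\le d$, the intrinsic cylinder lies in $Q_\rho$. In $Q_1$ we have $|D\tilde u|\le1$ and $|\tilde u|\le\sigma$. Hence $|Du|\le\lambda/2$ in $Q_{\rho-d}$.

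Start from $\rho=2/3$ and $\lambda=2^j$ with $j$ large, and repeat this step until $\lambda$ equals a power of two $\Lambda_0\ge6\sigma^{-2}$. The total loss of radius is at most $\sigma^{-2}/\Lambda_0\le1/6$, which proves the first statement. The second follows from \eqref{scale} with $r=\rho$ and $\lambda=\rho^{-1}\osc_{B_\rho}u$.
\end{proof}

\section{Ancient solutions}\label{s4}

\begin{proposition}\label{ancient}
Assume \eqref{power} on $\overline B_\Lambda$. If $u$ solves \eqref{P} in $\R^N\times(-\infty,0]$ with $|Du|\le\Lambda$, then $u$ does not depend on $t$.
\end{proposition}

\begin{proof}
Fix $\tau>0$. Constants below may also depend on $\tau$. For small $\eps>0$ define $T$ by $(1-(1-\eps)^2)\,T=\tau$, so that $T\le\tau/\eps$. Put $u_0=u(0,-T)$. The function
\[
v(x,t)=u_0+\frac{u\big((1-\eps)x,\ (1-\eps)^2(t+T)-T\big)-u_0}{1-\eps}
\]
solves \eqref{P} for $-T\le t\le0$, and $|Dv|\le\Lambda$. The difference $g=v-u$ satisfies
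\begin{equation}\label{initial}
|g(x,-T)|\le2\Lambda\eps|x|.
\end{equation}
By \eqref{time} we have $\eps|u_0|\le\eps\,(|u(0,0)|+C\sqrt T)\to0$. Therefore, locally uniformly,
\begin{equation}\label{final}
g(x,0)\to u(x,-\tau)-u(x,0)\qquad\text{as }\eps\to0 .
\end{equation}

Set
\[
\sigma=\frac\kappa{m-\kappa}\in(0,1],\qquad\gamma=\frac\sigma{2+\sigma},\qquad\mu=\eps^{1-\gamma},
\]
so that $\mu^{1+\sigma}=\eps^{1+\gamma}$. Fix an even integer $n>N/\gamma$, and let $\omega=c_N\mu^Ne^{-\mu|x|}$ have integral one. Test the equation for $g$ with $g^{n-1}\omega$, which is admissible because $g$ grows at most linearly. By \eqref{power} and Young's inequality,
\begin{align*}
\frac1n\frac d{dt}\int g^n\omega\,dx&\le\int g^{n-2}\big(\Gamma\mu\,|g|\,|Dg|^\kappa-\Gamma^{-1}|Dg|^m\big)\,\omega\,dx\\
&\le C\mu^{1+\sigma}\int|g|^{n-1+\sigma}\omega\,dx .
\end{align*}
Hence $y(t)=(\int g^n\omega\,dx)^{1/n}$ satisfies
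\[
y'\le C\eps^{1+\gamma}y^\sigma\le C\eps^{1+\gamma}(1+y).
\]
By \eqref{initial} we have $y(-T)\le C\eps/\mu=C\eps^\gamma$, while $T\eps^{1+\gamma}\le\tau\eps^\gamma$. Gronwall's lemma gives $y(0)\le C\eps^\gamma$. For each fixed $R$ and small $\eps$ we conclude that
\[
\int_{B_R}g(x,0)^n\,dx\le C\mu^{-N}\eps^{n\gamma}\le C\eps^{n\gamma-N}\to0 .
\]
Comparing with \eqref{final}, we get $u(\cdot,-\tau)=u(\cdot,0)$.
\end{proof}

\begin{lemma}\label{flat}
Let $\mathcal F$ be a family of fields satisfying \eqref{power} on $\overline B_\Lambda$ with the same constants, and compact for uniform convergence on $\overline B_\Lambda$. Suppose that, for each $A\in\mathcal F$, the solutions of \eqref{E} in $\R^N$ with $|Du|\le\Lambda$ are affine. Then for each $\eps>0$ there is $\rho_0\in(0,1/4)$ with the following property. If $A\in\mathcal F$, if $u$ solves \eqref{P} with $|Du|\le\Lambda$ in $Q_{1/2}$, and if $\rho\le\rho_0$, then
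\[
|u-\ell|\le\eps\rho\quad\text{in }Q_\rho
\]
for some affine $\ell$ with $|D\ell|\le\Lambda$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $A_j$, $u_j$ and $\rho_j\to0$, and set
\[
v_j(x,t)=\frac{u_j(\rho_jx,\rho_j^2t)-u_j(0,0)}{\rho_j}.
\]
By \eqref{time}, along a subsequence $v_j\to v$ locally uniformly in $\R^N\times(-\infty,0]$, and $A_j\to A\in\mathcal F$. Test the difference of the equations for $v_i$ and $v_j$ with $(v_i-v_j)\chi$, where $\chi\ge0$ is a cut-off function. By \eqref{power},
\[
\iint|Dv_i-Dv_j|^m\chi\,dX\le C_\chi\Big(\sup_{{\rm supp}\,\chi}|v_i-v_j|+\sup_{\overline B_\Lambda}|A_i-A_j|\Big).
\]
So the gradients converge in $L^m_{\rm loc}$, and $v$ solves \eqref{P}. By Proposition \ref{ancient} it is stationary, hence affine. This contradicts the choice of $u_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
The first assertion is Proposition \ref{ancient}, and (iii) clearly implies (i).

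Assume (i), and let $u$ be a Lipschitz solution of \eqref{E} in $\R^N$ with $u(0)=0$. As in the previous proof, $u(R_jx)/R_j$ converges locally uniformly to a Lipschitz solution $v$, along some sequence $R_j\to\infty$. Given $\eps>0$, take $\sigma$ from Proposition \ref{epsreg}. Since $v$ is differentiable at $0$, there are $\rho>0$ and a linear $\ell$ with $|v-\ell|\le\sigma\rho/2$ in $B_\rho$. For large $j$ it follows that $|u-\ell|\le\sigma\rho R_j$ in $B_{\rho R_j}$, and so $|Du-D\ell|\le\eps$ in $B_{\rho R_j/2}$. Thus $Du$ is constant, which proves (ii).

Assume (ii), and let $u$ be a Lipschitz solution of \eqref{P}. Apply Lemma \ref{flat} with $\mathcal F=\{A\}$, and then Proposition \ref{epsreg}. For each $\eps>0$ and each compact subset of the cylinder, we find $\rho>0$ such that the essential oscillation of $Du$ on $X_0+Q_\rho$ is at most $\eps$, for all $X_0$ in that subset. This proves (iii).
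\end{proof}

\section{A family of convex sets}\label{s5}

Let $K\subset\R^N$ be compact and convex, with support function $h(\xi)=\max_{z\in K}\xi\cdot z$, and let $B=\overline B_1$. For $\xi\in B$ and $k>0$ define
\begin{align*}
K(\xi,k)&=\{z\in K:\ \xi\cdot z\ge h(\xi)-k\},\\
M(\xi,k)&=\{y\in\R^N:\ \xi\pm y\in B,\ \ h(\xi+y)+h(\xi-y)-2h(\xi)\le k\}.
\end{align*}
The first set is a cap of $K$. The second is convex and symmetric.

\begin{proposition}\label{select}
For every $k>0$ and every Borel probability measure $\mu$ on $K$, there is $\xi\in B$ such that $|M(\xi,k)|>0$ and
\[
\mu\big(K(\xi,10k)\big)\le C(N)\,|M(\xi,k)|.
\]
\end{proposition}

\begin{proof}
For $z\in K$, the function $h_z(\xi)=h(\xi)-z\cdot\xi$ is non-negative, convex and $1$-homogeneous. The convex bodies
\[
D(z)=\{\xi\in B:\ h_z(\xi)\le10k\},\qquad D^*(z)=\{\xi\in B:\ h_z(\xi)\le100Nk\}
\]
contain a ball which does not depend on $z$, and $D^*(z)\subseteq10N\,D(z)$. Note that $z\in K(\xi,10k)$ exactly when $\xi\in D(z)$. By John's theorem there are a point $c_z$ and a centred ellipsoid $E_z$ with $c_z+E_z\subseteq D(z)\subseteq c_z+NE_z$. We call $c_z+\frac12E_z$ the core of $D(z)$.

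We claim that if the core of $D(z)$ contains a point $\xi\in D(z')$, then $D(z)\subseteq D^*(z')$. Indeed, the linear function $l=h_{z'}-h_z$ satisfies $l\ge-10k$ on $D(z)$, and $l(\xi)\le10k$. For $\zeta\in D(z)$, the point $\zeta'=\xi-(\zeta-\xi)/(4N)$ lies in $D(z)$. Hence
\[
l(\zeta)=(4N+1)\,l(\xi)-4N\,l(\zeta')\le(8N+1)\,10k,
\]
and so $h_{z'}(\zeta)\le100Nk$.

Choose a maximal family of points $z_i$ whose cores are pairwise disjoint. This family is finite. With $D_i^*=D^*(z_i)$ we have $\sum_i|D_i^*|\le(20N^2)^N|B|$, and by the claim every $D(z)$ is contained in some $D_i^*$.

Let $c_i+E_i$ be the John ellipsoid of $D_i^*$. Let $U$ be the set of points of $B$ which belong to none of the shells
\[
D_i^*\setminus\big(c_i+(1-\eps)(D_i^*-c_i)\big).
\]
For a small $\eps=\eps(N)$ we have $|U|\ge|B|/2$.

Let $\xi\in U\cap D(z)$, and choose $i$ with $D(z)\subseteq D_i^*$. By convexity, $\xi+\eps E_i\subseteq D_i^*$. The second differences of $h$ and $h_{z_i}$ coincide, so
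\[
h(\xi+y)+h(\xi-y)-2h(\xi)\le200Nk\qquad\text{for }y\in\eps E_i .
\]
By convexity again, $M(\xi,k)\supseteq\frac\eps{200N}E_i$. Therefore $|M(\xi,k)|\ge c|D(z)|$. Since caps are not empty, $|M(\xi,k)|>0$ for all $\xi\in U$. By Fubini's theorem,
\[
\int_U\frac{\mu(K(\xi,10k))}{|M(\xi,k)|}\,d\xi=\int_K\int_{U\cap D(z)}\frac{d\xi}{|M(\xi,k)|}\,d\mu(z)\le\frac1c ,
\]
and some $\xi\in U$ has the required property.
\end{proof}

\section{A Liouville theorem}\label{s6}

\begin{theorem}\label{liouville}
Let $A$ be continuous, non-constant and $\delta$-monotone. Then every Lipschitz solution of \eqref{P} in $\R^N\times(-\infty,0]$ is independent of time and affine.
\end{theorem}

\begin{proof}
By Proposition \ref{ancient} we may assume that $u$ solves \eqref{E}. Let $K$ be the closed convex hull of the essential range of $Du$, and let $h$ be its support function. Then
\begin{equation}\label{hlip}
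u(y)-u(x)\le h(y-x)\qquad\forall\,x,y\in\R^N .
\end{equation}
Fix $k>0$. We show that, for all large $R$, the essential oscillation of $Du$ on $B_R$ is at most $Ck$, with $C=C(N,\delta)$. Since $k$ is arbitrary, this proves the theorem.

\medskip
\emph{Step 0. Choice of the scale and of the direction.}
Set $\theta_*=k/(k+\diam K)$. By compactness of the unit ball, there is $r_*$ such that
\begin{equation}\label{near}
\esssup_{B_{r_*}}\,\xi\cdot Du>h(\xi)-k/2\qquad\text{for all }|\xi|\le1 .
\end{equation}
Replacing $u$ by $u(Rx)/R$, with $R$ large, does not change $A$ or $K$. So we may assume that
\[
r_*\le\frac1{2C_1\log(2/\theta_*)},
\]
where $C_1=C_1(N,\delta)\ge10$ is fixed in Step 2, and we must bound the oscillation of $Du$ on $B_1$.

Apply Proposition \ref{select} to the distribution of $Du$ on $B_2$. It gives a vector $\xi$, kept fixed from now on, and a set $M=M(\xi,k)$ of positive measure. Choose $p\in K$ with $\xi\cdot p=h(\xi)$, and let
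\[
\lambda=k+\diam K(\xi,k),\qquad\theta=k/\lambda\in[\theta_*,1].
\]
Replace $u$ by $(u-p\cdot x)/\lambda$, as in \eqref{scale}. The set $M$ does not change, $k$ becomes $\theta$, and we now have
\begin{equation}\label{norm}
\begin{gathered}
A\in\Cd,\qquad0\in K,\qquad h(\xi)=0,\qquad\diam K(\xi,\theta)=1-\theta,\\
|\{x\in B_2:\ \xi\cdot Du\ge-10\theta\}|\le C|M| .
\end{gathered}
\end{equation}
It suffices to prove that $\theta\ge c$ and that $|Du|\le C$ in $B_1$. Indeed, before the last normalisation these two bounds give $|Du-p|\le Ck/\theta\le Ck$. We use the notation \eqref{Phi}, and note that $S_su\le0$ for all $s>0$.

\medskip
\emph{Step 1. The endpoints of a steep segment.}
Let $\omega\ge\theta$ and suppose that $S_su(x)\ge-\omega$. We claim that
\begin{equation}\label{tube}
\osc_{B_{\theta s/2}(x')}u\le C\omega s,\qquad|Du|\le\frac{C\omega}\theta\ \text{ in }B_{\theta s/4}(x'),\qquad\text{for }x'\in\{x,x+s\xi\}.
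\end{equation}

First we check that $h(\xi+y)\le\theta$ for $|y|\le\theta$. The cap $K(\xi,\theta)$ contains $0$, so it lies in $\overline B_1$, and $(\xi+y)\cdot z\le\theta$ for $z$ in the cap. Any other $z\in K$ is a positive multiple of a point $z'$ of the cap with $\xi\cdot z'=-\theta$, and then $(\xi+y)\cdot z'\le0$.

By \eqref{hlip}, the functions
\[
u(x)+\theta s-u\ \text{ in }B_{\theta s}(x+s\xi),\qquad u-u(x+s\xi)+\theta s\ \text{ in }B_{\theta s}(x)
\]
are therefore non-negative, and they are at most $2\omega s$ at the centres. They solve \eqref{E} for the fields $-A(-\,\cdot)$ and $A$, both in $\Cd$. Proposition \ref{harnack} and \eqref{lipE} give \eqref{tube}.

\medskip
\emph{Step 2. A long steep segment.}
We prove that, for a suitable $C_1$, there is $x_1$ with
\begin{equation}\label{long}
x_1\in B_{1/2},\qquad S_ru(x_1)>-\theta,\qquad\text{where }r=\frac1{2C_1\log(2/\theta)} .
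\end{equation}
This rests on the following sharper form of Lemma \ref{halve}.

\smallskip
\emph{Claim. There is $C_0$ such that, if $L\ge-\theta$, $\eps\in(0,1/2]$, $d=C_0\log(1/\eps)$ and $S_su\le L$ in $B_{ds}(x_0)$, then $S_{s/2}u(x_0)\le L+\eps$.}
\smallskip

By translation and dilation we may take $x_0=0$ and $s=1$. We have $\Psi\le\theta\le1$. By \eqref{tube}, both $|Du(x)|$ and $|D\Phi(x,s)|$ are bounded by $C$ a.\,e.\ on $\{\Phi>0\}$. In particular $\Psi$ is $C$-Lipschitz. Put
\[
g(x,s)=|D\Phi_+(x,s)|,\qquad\mathcal E(x)=\int_0^1g\;a(Du(x),g)\,ds\le C .
\]
For fixed $x$, the quantity $a(Du(x),g)$ is a non-decreasing function of $g$. So Lemma \ref{line} with $b=1$ and Chebyshev's integral inequality give, for a.\,e.\ $x\in B_d$,
\begin{equation}\label{cheb}
\Psi\int_0^1a(Du,g)\,ds\le\int_0^1g\,ds\,\int_0^1a(Du,g)\,ds\le\mathcal E .
\end{equation}
Test \eqref{eqPhi} with $\Phi_+\chi$, where $\chi=(e^{-\mu|x|}-e^{-\mu d})_+$, and integrate in $s$. By $\delta$-monotonicity, \eqref{a} and \eqref{cheb}, there is $c_1=c_1(N,\delta)>0$ such that
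\[
c_1\int\mathcal E\chi\,dx\le\int\mathcal E\,|D\chi|\,dx\le\mu\int\mathcal E\chi\,dx+C\mu\,d^Ne^{-\mu d}.
\]
We take $\mu=c_1/2$. By \eqref{power}, Jensen's inequality and Lemma \ref{line}, we have $\mathcal E\ge c\int_0^1g^m\,ds\ge c\Psi^m$. Since $\Psi$ is Lipschitz, and $\chi\ge c$ in $B_1$ once $d\ge2$, we obtain
\[
\Psi(0)^{m+N}\le Cd^Ne^{-\mu d}.
\]
For large $C_0$ this gives $\Psi(0)\le\eps/2$, and the Claim follows.

Now suppose that $S_ru\le-\theta$ in $B_{1/2}$. Apply the Claim successively with $s=2^{-j}r$ and $\eps=2^{-j-2}\theta$, for $j\ge0$. The total increase of the slope is $\theta/2$, and the total loss of radius is
\[
C_0\,r\sum_{j\ge0}2^{-j}\log(2^{j+2}/\theta)\le C'r\log(2/\theta).
\]
If $C_1\ge C'+2$, the remaining radius is at least $r$, and $r\ge r_*$. Hence $\xi\cdot Du\le-\theta/2$ in $B_{r_*}$. This contradicts \eqref{near}, so \eqref{long} holds.

\medskip
\emph{Step 3. The bound $\theta\ge c$.}
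We may assume $\theta\le1/2$. Let $\varrho=r/3$ and
\[
G=\varrho\,(S_\varrho u+5\theta)_+,\qquad\Sigma=\{G>0\}\cap B_1 .
\]
For a.\,e.\ $x\in\Sigma$, the non-positive function $\xi\cdot Du(x+s\varrho\xi)$ has mean larger than $-5\theta$ over $s\in(0,1)$. It is thus larger than $-10\theta$ for at least half of these $s$. By Fubini's theorem and \eqref{norm}, $|\Sigma|\le C|M|$.

Let $0\le\chi\le1$ be a cut-off function supported in $B_1$, with $\chi=1$ in $B_{3/4}$. We have $0\le G\le5\theta$. By \eqref{tube}, the gradients $Du(x)$ and $Du(x+\varrho\xi)$ are bounded by $C$ on $\Sigma$. Testing \eqref{eqPhi}, for $s=\varrho$, with $G\chi$ therefore gives
\[
\int|DG|^m\chi\,dx\le C\theta\,|\Sigma| .
\]
By H\"older's inequality,
\begin{equation}\label{upper}
\int|D(G\chi)|\,dx\le C\theta^{1/m}|\Sigma|\le C\theta^{1/m}|M| .
\end{equation}

We now bound the same integral from below. For $y\in M$, join $x_1$ to $x_1+r\xi$ by the three steps $\varrho(\xi+y)$, $\varrho\xi$ and $\varrho(\xi-y)$. By \eqref{long} and \eqref{hlip},
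\[
-3\theta<h(\xi+y)+S_\varrho u\big(x_1+\varrho(\xi+y)\big)+h(\xi-y)\le\theta+S_\varrho u\big(x_1+\varrho(\xi+y)\big).
\]
Hence $G\ge\theta\varrho$ on the set $M'=x_1+\varrho(\xi+M)$, which is contained in $B_{3/4}$.

Choose $z,z'\in K(\xi,\theta)$ with $|z-z'|=1-\theta\ge1/2$. For $y\in M$,
\[
\theta\ge h(\xi+y)+h(\xi-y)\ge-2\theta+y\cdot(z-z').
\]
As $M$ is symmetric, it lies in a slab of width $12\theta$ orthogonal to $z-z'$. So the projection of $M'$ along $z-z'$ has area at least $\varrho^{N-1}|M|/(12\theta)$. On each line parallel to $z-z'$ which meets $M'$, the compactly supported function $G\chi$ has variation at least $\theta\varrho$. Consequently
\[
\int|D(G\chi)|\,dx\ge\frac{\varrho^N|M|}{12}.
\]
Comparing with \eqref{upper}, we find $\theta^{1/m}\log^N(2/\theta)\ge c$. Therefore $\theta\ge c$.

\medskip
\emph{Step 4. Conclusion.}
By Step 3 we also have $r\ge c$. If $S_su(x_1)\ge-\omega$ with $\omega\ge\theta$, the first bound in \eqref{tube} gives $S_{s'}u(x_1)\ge-C\omega$ for $s'=(1+\theta/4)s$. Starting from \eqref{long}, after at most $C$ such steps we reach a length $s$ with $\theta s\ge8$ and $S_su(x_1)\ge-C$. The second bound in \eqref{tube} now gives $|Du|\le C$ in $B_2(x_1)\supseteq B_1$.
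\end{proof}

\section{A regularising procedure}\label{s7}

From now on constants may also depend on $\beta,q_1,q_2$. We write $\|f\|$ for the norm of $L^{q_2}(-1,0;L^{q_1}(B_1))$, and set
\[
e(z)=(1+|A(z)|)(1+|z|).
\]

\begin{definition}
Let $A\in\Cd$ and $\eps>0$. We call $u$ an \emph{$\eps$-solution} if $|u|\le1$ in $Q_1$, $e(Du)\in L^1(Q_1)$, and $u_t-\Div V=f$ in the sense of distributions, where
\[
\|f\|\le\eps,\qquad|V-A(Du)|\le\eps\,|X|^\beta\,(1+|A(Du)|).
\]
\end{definition}

For an $\eps$-solution, $\varphi(|Du|)$ and $\psi(|V|)$ are integrable. By \eqref{young} and Jensen's inequality, truncations of $u$ can then be used as test functions, after mollification.

\begin{lemma}[Caccioppoli inequality]\label{cacc}
There is $\eps_0\in(0,1/2)$ with the following property. Let $u$ be an $\eps_0$-solution, let $\ell$ be affine with $|\ell(0)|\le3$ and $|D\ell|\le\Lambda_0$, and let $w$ be $(u-\ell)_+$ or $(\ell-u)_+$. If $\chi$ is a $C^1$ function with values in $[0,1]$ which vanishes near the parabolic boundary of $Q_1$, then
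\[
\esssup_t\int w^2\chi^m\,dx+\iint_{\{w>0\}}e(Du)\,\chi^m\,dX\le C\big(1+\|\chi\|_{C^1}\big)^m\iint_{\{w\chi>0\}}(1+|f|)\,dX .
\]
\end{lemma}

\begin{proof}
We test the equation with $\pm w\chi^m$, noting that $w\le C$. For small $\eps_0$, $\delta$-monotonicity and \eqref{growth} give
\[
V\cdot(Du-D\ell)\ge c\,e(Du)-C,\qquad|V|\le2(1+|A(Du)|).
\]
The term containing $D\chi$ is handled by the inequality
\[
(1+|A(Du)|)\,\chi^{m-1}|D\chi|\le\sigma\,e(Du)\,\chi^m+C_\sigma|D\chi|^m,\qquad\sigma>0 .
\]
This is evident where $|D\chi|\le\sigma(1+|Du|)\chi$, and it follows from \eqref{growth} elsewhere. The remaining terms are bounded by the right-hand side of the statement.
\end{proof}

\begin{lemma}\label{degiorgi}
For all $\rho,\sigma\in(0,1/2)$ there is $\nu>0$, depending only on $\rho,\sigma,N,\delta,q_1,q_2$, with the following property. If $u$ is an $\eps_0$-solution, $\ell$ is affine with $|\ell(0)|\le2$ and $|D\ell|\le\Lambda_0$, and
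\[
|\{|u-\ell|>\sigma\}\cap Q_\rho|\le\nu,
\]
then $|u-\ell|\le2\sigma$ a.\,e.\ in $Q_{\rho/2}$.
\end{lemma}

\begin{proof}
Here constants also depend on $\rho$ and $\sigma$. We bound $u-\ell$ from above, the other bound being symmetric. Let
\[
U_j=\{u-\ell>(2-2^{-j})\sigma\}\cap Q_{(1+2^{-j})\rho/2},\qquad Y_j=\iint_{U_j}(1+|f|)\,dX,
\]
and let $\mu_j(t)$ be the measure of the section of $U_j$ at time $t$. Apply Lemma \ref{cacc} to $w=(u-\ell-(2-2^{-j})\sigma)_+$, with a cut-off function between the $j$-th and the $(j+1)$-th cylinder. On $U_{j+1}$ we have $w\ge2^{-j-1}\sigma$. Using the Sobolev inequality in $W^{1,1}_0$ for $w\chi^m$ at each time, we get
\[
\esssup_t\mu_{j+1}(t)+\int\mu_{j+1}(t)^{1-1/N}dt\le C^{j+1}Y_j .
\]
Let $q_1',q_2'$ be the conjugate exponents. By \eqref{source}, $q_2'<\infty$ and $q_2'/q_1'\ge1-1/N$. H\"older's inequality then gives
\[
Y_{j+1}\le C\Big(\int\mu_{j+1}^{q_2'/q_1'}dt\Big)^{1/q_2'}\le C^{j+1}Y_j^{1+\gamma},\qquad\gamma=\frac1N\Big(1-\frac N{q_1}-\frac1{q_2}\Big)>0 .
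\]
The first of these inequalities, written for $Y_0$, shows that $Y_0$ is small when $\nu$ is small. In that case $Y_j\to0$.
\end{proof}

\begin{lemma}[Regularised problems]\label{approx}
Let $u$ be an $\eps$-solution, with $\eps\le\eps_0$. There are a field in $\Cd$ and a corresponding Lipschitz solution $v$ of \eqref{P} in $Q_{2/3}$ such that
\[
|v|\le1,\qquad\iint_{Q_{2/3}}|u-v|^2\,dX\le C\eps .
\]
\end{lemma}

\begin{proof}
Let $u_n,V_n,f_n$ be the mollifications of $u,V,f$ by standard kernels supported in $\{t>0\}$. For large $n$ they are smooth on $\overline{Q_{3/4}}$, with $|u_n|\le1$ and $\partial_tu_n-\Div V_n=f_n$. Consider the fields
\[
A_j=c_j\Big[\big(A^{-1}+j^{-1}{\rm Id}\big)^{-1}+j^{-1}{\rm Id}\Big],
\]
where $c_j>0$ is chosen so that $A_j\in\Cd$. They are Lipschitz and strongly monotone. The point $y=(A^{-1}+j^{-1}{\rm Id})^{-1}(z)$ satisfies $y=A(z-y/j)$ and $|y|\le|A(z)|$. Hence $c_j\to1$ and $A_j\to A$ locally uniformly. By \eqref{growth}, also $A_j^{-1}\to A^{-1}$ locally uniformly.

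Let $v$ solve $v_t=\Div A_j(Dv)$ in $Q_{3/4}$, with $v=u_n$ on the parabolic boundary. The maximum principle gives $|v|\le1$. The spatial difference quotients of $v$ solve linear uniformly parabolic equations with bounded measurable coefficients. Hence $Dv$ is bounded in $Q_{2/3}$, by the De Giorgi--Nash--Moser theorem \cite[Chapter III]{LSU}.

Test the difference of the two equations with $v-u_n$, and apply \eqref{three} for $A_j$ with $z=Dv$, $w=A_j^{-1}(V_n)$ and $y=Du_n$. We obtain
\[
\sup_t\int_{B_{3/4}}|v-u_n|^2\,dx\le C\eps+C\iint_{Q_{3/4}}|V_n-A_j(Du_n)|\,|A_j^{-1}(V_n)-Du_n|\,dX .
\]
For fixed $n$, as $j\to\infty$ the last integral converges to the same expression with $A$ in place of $A_j$. By \eqref{young} and Jensen's inequality, the new integrand is bounded by the mollification of $C(\varphi(|Du|)+\psi(|V|))$, which converges in $L^1$. So, as $n\to\infty$, the integral converges to
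\[
I=\iint_{Q_{3/4}}|V-A(Du)|\,|A^{-1}(V)-Du|\,dX .
\]
Since $|V|\le2(1+|A(Du)|)$, \eqref{qs} for $A^{-1}$ and \eqref{growth} give $|A^{-1}(V)|\le C(1+|Du|)$. Therefore
\[
I\le C\eps\iint_{Q_{3/4}}e(Du)\,dX\le C\eps,
\]
by Lemma \ref{cacc} with $\ell=-2$. It remains to take first $n$ and then $j$ large.
\end{proof}

\section{Proof of the main result}\label{s8}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. Decay for $\eps$-solutions.}
Fix $C_2\ge1$ such that
\[
C_2^{-2}\le\frac1{2a(p,1/2)}\le C_2^2\qquad\text{for all }A\in\Cd,\ |p|\le\Lambda_0 .
\]
By Theorem \ref{liouville}, Lemma \ref{flat} applies to $\mathcal F=\Cd$ with $\Lambda=\Lambda_0$. Let $\rho_0$ be the radius it gives for the value $\eps_1=1/(16C_2)$. Let $\rho\le\rho_0$, to be fixed below, and put $r=\rho/(2C_2)$.

Let $u$ be an $\eps$-solution, and take $v$ from Lemma \ref{approx}. By Corollary \ref{lip}, $|Dv|\le\Lambda_0$ in $Q_{1/2}$. Hence there is an affine $\ell$, with slope $|p|\le\Lambda_0$ and $|\ell(0)|\le2$, such that $|v-\ell|\le\eps_1\rho$ in $Q_\rho$. It follows that
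\[
|\{|u-\ell|>2\eps_1\rho\}\cap Q_\rho|\le\frac{C\eps}{(\eps_1\rho)^2}.
\]
If $\eps$ is small in terms of $\rho$, Lemma \ref{degiorgi} gives
\[
|u-\ell|\le4\eps_1\rho=r/2\qquad\text{a.\,e.\ in }Q_{\rho/2}.
\]

Apply \eqref{scale} at the origin, with this $\ell$ and $r$ and with $\lambda=1/2$. We have $(r/C_2)^2\le\tau\le\rho^2/4$, so $|\tilde u|\le1$ in $Q_1$. Moreover, $1+|A(Du)|\le C(1+|\tilde A(D\tilde u)|)$ at corresponding points, and therefore
\[
\|\tilde f\|\le C\rho^{1-N/q_1-2/q_2}\,\eps,\qquad|\tilde V-\tilde A(D\tilde u)|\le C\rho^\beta\eps\,|X|^\beta(1+|\tilde A(D\tilde u)|).
\]
We fix $\rho$ so small that $\tilde u$ is again an $\eps$-solution, and then we fix $\eps$. Both depend only on $N,\delta,\beta,q_1,q_2$.

The argument can now be iterated. With $\varrho=r/C_2$, we find affine functions $\ell_j$, with $\ell_0=0$, such that
\begin{equation}\label{decay}
|u-\ell_j|\le(r/2)^j\ \text{ a.\,e.\ in }B_{r^j}\times(-\varrho^{2j},0],\qquad|D\ell_{j+1}-D\ell_j|\le2^{-j}\Lambda_0 .
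\end{equation}

\medskip
\emph{Step 2. Reduction to $\eps$-solutions.}
Let $u$ be as in the statement, and let $\mathcal O\Subset\Omega_T$ be open. From now on constants may also depend on $\mathcal O$, $u$, $\cA$ and $f$. For $X_0\in\mathcal O$ set
\[
A=\cA(X_0,\cdot)-\cA(X_0,0),\qquad V=\cA(X,Du)-\cA(X_0,0).
\]
By continuity and compactness, $|\cA(X_0,0)|\le C$ and $a(0,1)\simeq1$, uniformly in $X_0$. By \eqref{coef}, $e(Du)$ is locally integrable.

Let $b\ge1$ be a bound for $|u|$ in a neighbourhood of $\overline{\mathcal O}$. Apply \eqref{scale} at $X_0$, with $\ell=0$, a large $\lambda$, and radius $b/\lambda$. Then $\tau=b^2/(\lambda\,a(0,\lambda))$ and $|\tilde u|\le1$ in $Q_1$, while
\begin{gather*}
\|\tilde f\|\le C\lambda^{-1+N/q_1+1/q_2}\,a(0,\lambda)^{-1+1/q_2},\\
|\tilde V-\tilde A(D\tilde u)|\le C\big(b/\lambda+\sqrt\tau\big)^\beta\,|X|^\beta\,(1+|\tilde A(D\tilde u)|).
\end{gather*}
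So $\tilde u$ is an $\eps$-solution for a large $\lambda$ which does not depend on $X_0$. For this $\lambda$, the value of $\tau$ is bounded below uniformly in $X_0$.

\medskip
\emph{Step 3. Conclusion.}
By \eqref{decay}, there is $c_0>0$ such that for each $X_0\in\mathcal O$ we have affine functions $\ell_j^{X_0}$ and a vector $p(X_0)$, with $|p(X_0)|\le C$, satisfying
\begin{gather*}
|u-\ell_j^{X_0}|\le C(r/2)^j\quad\text{a.\,e.\ in }B_{c_0r^j}(x_0)\times(t_0-c_0^2\varrho^{2j},t_0],\\
|D\ell_j^{X_0}-p(X_0)|\le C2^{-j}.
\end{gather*}
If $|X_0-X_1|\le c_0\varrho^j/2$, the $j$-th cylinders at $X_0$ and $X_1$ share a ball of radius $c_0r^j/2$ during a time interval of positive length. Hence $|D\ell_j^{X_0}-D\ell_j^{X_1}|\le C2^{-j}$. It follows that
\[
|p(X_0)-p(X_1)|\le C|X_0-X_1|^\alpha,\qquad\alpha=\frac{\log2}{\log(1/\varrho)} .
\]

Finally, mollify $Du$ in space at scale $c_0r^j/2$. The result is within $C2^{-j}$ of $D\ell_j^{X_0}$ a.\,e.\ in $B_{c_0\varrho^j/2}(x_0)\times(t_0-c_0^2\varrho^{2j},t_0)$. These open sets cover $\mathcal O$ as $X_0$ varies, so the mollification is within $C2^{-j}$ of $p$ a.\,e.\ in $\mathcal O$. Letting $j\to\infty$, we conclude that $Du=p$ a.\,e.\ in $\mathcal O$.
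\end{proof}

\end{document}
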